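# Radiation emitted in two-soliton collisions of the perturbed KdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract**

The dispersive wave that the second-order obstacle to integrability generates in a collision of two KdV solitons is computed exactly. Its spectrum is a single Euler integral, and the wave is nonzero for every pair of distinct wave numbers. For a class of equations that includes the Kawahara and generalized KdV equations, the true solution is proved to emit this wave, for any fixed ratio of soliton speeds. The size of the remainder, the gain of the fast soliton and the loss of the slow one are determined, with their leading constants, for all times after the collision.

---

Long, weak waves in shallow water, anharmonic lattices and plasmas obey the KdV equation only to leading order. With two further orders retained, the evolution equation is typically

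$$
\begin{aligned}
&w_t+6ww_1+w_3+\varepsilon\,(a_1w_5+a_2ww_3+a_3w_1w_2+a_4w^2w_1)\\
&\quad+\varepsilon^2(b_1w_7+b_2ww_5+b_3w_1w_4+b_4w^2w_3+b_5w_2w_3+b_6ww_1w_2+b_7w^3w_1+b_8w_1^3)=O(\varepsilon^3).
\end{aligned}\tag{1}
$$

Here $0<\varepsilon\ll1$, and numerical subscripts on $w,u,z,\zeta$ denote $x$-derivatives. The signs are those of [2]. The reflection $x\to-x$ gives those of [1].

Kodama's Normal Form theorem [3], as stated in [2, Proposition 3.1 and Lemma 5.1], provides a substitution

$$w=u+\varepsilon\varphi^{(1)}[u]+\varepsilon^2\varphi^{(2)}[u]\tag{2}$$

that transforms Eq. (1) into

$$u_t+6uu_1+u_3+\varepsilon a_1S_5[u]+\varepsilon^2\Big(b_1S_7[u]+\frac{\mu}{60}J[u]\Big)=O(\varepsilon^3).\tag{3}$$

$S_5=u_5+\dots$ and $S_7=u_7+\dots$ are the next flows of the KdV hierarchy. The $\varphi^{(n)}$ are polynomials in $u$, its derivatives, $\partial_x^{-1}u$ and $\partial_x^{-1}(u^2)$, with a local factor in every monomial. The coefficient of the obstacle to integrability is

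$$
\begin{aligned}
\mu={}&-560b_1+170b_2-60b_3-8b_4+24b_5-9b_6+3b_7+24b_8\\
&+\tfrac{10}{3}a_1(240a_1-67a_2+6a_4)+\tfrac13a_2(4a_2+30a_3+a_4)-a_3(2a_3+a_4).
\end{aligned}\tag{4}
$$

The obstacle $J$ may be any combination of the seven nonlinear $\varepsilon^2$ monomials of Eq. (1) on which the first line of Eq. (4) equals 60. Following the idea that an obstacle should vanish on a single soliton [4], choose

$$J=u_1u_4-u_2u_3+6u_1^3 .\tag{5}$$

On KdV solutions $J=u_{xx}u_t-u_xu_{xt}$, which is zero for every traveling wave.

Zarmi [1] found numerically that the first-order perturbation creates solitons and anti-solitons along the original trajectories, and concluded that the multiple-soliton nature of the solution survives. He later observed a dispersive wave in second order, again numerically [5]. Hiraoka and Kodama [2] had derived formulas for the radiated energy and the changes of soliton parameters by formal perturbation theory. Simulations support the predicted fourth order of these changes [6].

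Proofs of inelasticity concern other regimes. Martel and Merle treated the quartic KdV equation for very different or nearly equal speeds [7], and, partly with Mizumachi, the BBM equation [8]. Muñoz [9] treated small solitons for general nonlinearities, provided that the speed ratio is smaller than a power of the perturbation, and asked whether this restriction can be relaxed. His upper and lower bounds on the remainder differ by a power of that ratio. Liu and Yang [10] recently excluded elastic collisions at all speed ratios for the pure quartic equation, but their theorem does not give the size of the remainder. The present paper obtains the leading term of the remainder for any fixed ratio. To my knowledge, this has not been proved before for a non-integrable equation of KdV type.

The first-order waves of [1] can be dealt with at once. For an $N$-soliton KdV solution $u$, they obey

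$$\mathcal L\omega\equiv\omega_t+6u\omega_x+\omega_{xxx}=u^3-u_1^2+uu_2 .\tag{6}$$

Let $q_x=u$, with $q\to\pm2\sum k_j$ as $x\to\pm\infty$. Then $q_t=-3u^2-u_2$, so that $\mathcal L(uq)=3u^3+3u_1^2+3uu_2$, while $\mathcal Lu_1=-6u_1^2$. The squared bound states $\psi_j^2$ of $\partial_x^2+u$ solve $\mathcal L\psi_j^2=0$. Each tends to the same multiple of soliton $j$ as $t\to\pm\infty$ [11]. Hence Eq. (6) is solved by

$$\omega=\tfrac13(u_1+uq)+\sum_jC_j\psi_j^2 .\tag{7}$$

The combination $u_1+uq$ vanishes for a single soliton. Any other soliton adds $2k_l$ to $q$ if it lies to the left, and $-2k_l$ if it lies to the right. Along trajectory $j$, therefore, $\omega$ tends to $\omega_j^\pm$ times that soliton, with

$$\omega_j^+-\omega_j^-=\tfrac43\sum_lk_l\operatorname{sgn}(k_j-k_l).\tag{8}$$

For pair creation the amplitudes are $\frac43k_2$ and $-\frac43k_1$. This proves the asymptotic form and the zero-mass relation observed in [1]. Eq. (7) is, in substance, Kodama's first-order transformation, and the new results begin in second order.

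Fix $k_1>k_2>0$. Write $v_j=4k_j^2$, $\sigma=k_1^2+k_2^2$ and $s_j(x)=2k_j^2\operatorname{sech}^2k_jx$. From now on $u$ is the two-soliton KdV solution

$$u=2\partial_x^2\ln\tau,\qquad\tau=k_1\cosh\theta_1\cosh\theta_2-k_2\sinh\theta_1\sinh\theta_2,\qquad\theta_j=k_j(x-v_jt).\tag{9}$$

As $t\to\pm\infty$, it approaches $\sum_js_j(x-v_jt-x_j^\pm)$ exponentially. Consequently, $J[u]$ and its derivatives decay exponentially in $|x|+|t|$. The obstacle adds the term $-\frac{\mu}{60}\varepsilon^2\zeta$ to $w$, where

$$\zeta_t+6(u\zeta)_x+\zeta_3=J[u].\tag{10}$$

**The first result** is that Eq. (10) has a solution that is bounded in every Sobolev space $H^m$, tends to zero as $t\to-\infty$, and satisfies, for some constants $C_j$,

$$\zeta-\sum_jC_j\,s_j'(x-v_jt-x_j^+)-r\to0\quad\text{in }H^m\text{ as }t\to+\infty.\tag{11}$$

Here $r$ is the free dispersive wave

$$r(t,x)=\frac1\pi\int_{-\infty}^{\infty}M(-\kappa)\prod_{j=1}^2\frac{\kappa-ik_j}{\kappa+ik_j}\;e^{2i(\kappa x+4\kappa^3t)}\,d\kappa ,\tag{12}$$

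and its spectrum is the Schwartz function

$$
\begin{gathered}
M(\kappa)=-\frac{192\pi}{5}\,\frac{\kappa}{\sinh\pi\alpha_1}\int_{-k_2}^{k_2}y\,(y-i\kappa)^2\Big(\frac{k_1-y}{k_1+y}\Big)^{i\alpha_1}\Big(\frac{k_2+y}{k_2-y}\Big)^{i\alpha_2}dy,\\
\alpha_1=\frac{\kappa(\kappa^2+k_2^2)}{k_1(k_1^2-k_2^2)},\qquad\alpha_2=\frac{\kappa(\kappa^2+k_1^2)}{k_2(k_1^2-k_2^2)} .
\end{gathered}\tag{13}
$$

The wave is present in every collision, because

$$M'(0)=-\frac{96i}{5}(k_1^2-k_2^2)\Big[\sigma\ln\frac{k_1+k_2}{k_1-k_2}-2k_1k_2\Big]\ne0 .\tag{14}$$

**The main result** concerns true solutions of

$$w_t+\big(w_2-\beta w_4+f(w)\big)_x=0,\qquad\beta=\varepsilon d,\qquad f(w)=\varepsilon^{-2}g(\varepsilon w),\tag{15}$$

where $d\ge0$ and $g(s)=3s^2+g_3s^3+g_4s^4+O(s^5)$ is smooth. This is a fixed equation, rescaled to describe waves of amplitude $O(\varepsilon)$. It has the form of Eq. (1), with

$$\mu=800d^2-60dg_3+12g_4 .$$

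For the Kawahara equation ($d=1$, $g=3s^2$), $\mu=800$.

Let $Q_j=s_j+O(\varepsilon)$ be the even solitary wave of speed $v_j$, constructed below. Put $T=\ln^2\varepsilon$ and $\|z\|^2=\int(z^2+z_1^2+\beta z_2^2)$. Let $\varepsilon$ be sufficiently small, and let $w\in C(\mathbb R;H^2)$ be any solution that, at some initial time, satisfies

$$\|w-Q_1(\cdot-x_1^0)-Q_2(\cdot-x_2^0)\|\le\varepsilon^3,\qquad x_2^0-x_1^0\ge v_1T .\tag{16}$$

Then, after a translation of $x$ and $t$, one has for all $t\ge T$

$$w=\sum_jQ_j(x-x_j(t))+z,\qquad\|z(t)\|\le C\varepsilon^2,\qquad\Big\|z(T)+\frac{\mu}{60}\varepsilon^2r(T)\Big\|=o(\varepsilon^2).\tag{17}$$

Moreover, uniformly in $t\ge T$,

$$
\begin{gathered}
\int z^2=\varepsilon^4\mathcal E_0+o(\varepsilon^4),\qquad\int(z_1^2+\beta z_2^2)=\varepsilon^4\mathcal E_1+o(\varepsilon^4),\\
\mathcal E_n=\frac{\mu^2}{3600\pi}\int_{-\infty}^\infty(2\kappa)^{2n}|M(\kappa)|^2d\kappa ,
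\end{gathered}\tag{18}
$$

and the region $x>v_2t/2$ contributes only $o(\varepsilon^4)$ to the two integrals of $z$. Finally, let $P_j$ be the integral of $w^2$ within distance $T^{3/4}$ of soliton $j$. Its change from the initial time to any $t\ge T$ is

$$\delta P_1=\varepsilon^4\,\frac{\mathcal E_1+v_2\mathcal E_0}{v_1-v_2}+o(\varepsilon^4),\qquad\delta P_2=-\varepsilon^4\,\frac{\mathcal E_1+v_1\mathcal E_0}{v_1-v_2}+o(\varepsilon^4).\tag{19}$$

A solution that tends to the sum of these two solitary waves as $t\to-\infty$ satisfies Eq. (16). If $\mu\ne0$, then $\mathcal E_0>0$, so it cannot tend to a sum of two solitary waves as $t\to+\infty$.

In the proofs, $c,C,\gamma$ are positive constants independent of $\varepsilon$ and $t$, and $\langle\cdot,\cdot\rangle$ is the $L^2$ product.

**The derivation of Eqs. (11) and (12)** uses the squared-eigenfunction expansion of Sachs [12], of which a short proof is included. The Darboux transformation [13] gives the eigenfunction

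$$\psi=e^{i(\kappa x+4\kappa^3t)}p,\qquad p=\kappa^2+i\kappa\frac{\tau_x}{\tau}-\frac{\tau_{xx}}{2\tau}+\frac\sigma2 .\tag{20}$$

Equivalently, $-\tau\psi$ is the Wronskian of $\cosh\theta_2$, $\sinh\theta_1$ and the exponential. Thus $\psi(ik_j)=\pm\psi(-ik_j)$, and these values are multiples of the bound states $\psi_1=\cosh\theta_2/\tau$ and $\psi_2=\sinh\theta_1/\tau$.

Set $\Delta=(\kappa^2+k_1^2)(\kappa^2+k_2^2)$ and $\Phi=\psi^2/\Delta$. The Lax pair implies

$$\Phi_{xxx}+4(u+\kappa^2)\Phi_x+2u_1\Phi=0,\qquad\Phi_t=2u_1\Phi+(4\kappa^2-2u)\Phi_x .\tag{21}$$

Hence $\mathcal L\Phi=0$, and $\Phi_x$ solves the homogeneous version of Eq. (10). Define

$$\Lambda[G]=\frac1{2\pi i}\,\mathrm{p.v.}\!\int_{-\infty}^\infty G\,\frac{d\kappa}\kappa-\frac12\sum_j\big(\operatorname{Res}_{ik_j}-\operatorname{Res}_{-ik_j}\big)\frac G\kappa .\tag{22}$$

At equal times,

$$\Lambda[\Phi(x,\kappa)\Phi(x',-\kappa)]=\tfrac12\operatorname{sgn}(x-x').\tag{23}$$

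To see this, write the product as $\Gamma(\kappa)^2$, with $\Gamma=\psi(x,\kappa)\psi(x',-\kappa)/\Delta$. The difference $\Gamma(\kappa)-\Gamma(-\kappa)$ is entire and vanishes at zero. The residues of $\Gamma(\kappa)^2/\kappa$ and of $\Gamma(-\kappa)^2/\kappa$ have the same sum. This sum therefore equals that for $\Gamma(\kappa)\Gamma(-\kappa)/\kappa$. It is 1, because $\Gamma(\kappa)\Gamma(-\kappa)$ is rational and tends to 1 at infinity. Closing the contour upward for $x>x'$ and downward for $x<x'$ gives Eq. (23).

The integrand in Eq. (23) is $e^{2i\kappa(x-x')}/\kappa+O(\kappa^{-2})$ at large $\kappa$. Integration against a Schwartz function of $x'$ may thus be performed first, and an $x$-derivative then reproduces that function. By Duhamel's principle, Eq. (10) is solved by

$$\zeta=\Lambda\Big[\Phi_x(t,x,\kappa)\int_{-\infty}^tdt'\!\int dx'\,J(t',x')\,\Phi(t',x',-\kappa)\Big],\tag{24}$$

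with the residues taken under the inner integrals.

For real $\kappa$ the inner integral is a Schwartz function. In $\Phi_x/\kappa$, the term $2i\Phi$ is controlled by Plancherel's theorem. The remaining term contains $\partial_x(p^2)$, which is exponentially localized on the solitons, and its principal-value integral grows at most polynomially. The poles at $\pm ik_j$ are double. Their residues involve only $\psi_j^2$ and $\partial_\kappa\psi^2(\pm ik_j)$, which are polynomially bounded and have localized $x$-derivatives.

The decay of $J$ now shows that $\zeta\to0$ in $H^m$ as $t\to-\infty$. It also shows that, as $t\to+\infty$, the $t'$-integral may be extended to the whole line with an exponentially small error. The inner integral then becomes $M(-\kappa)$, where $M$ is defined by

$$M(\kappa)=\iint J\,\Phi\,dx\,dt .\tag{25}$$

Under $(x,t)\to(-x,-t)$, $J$ is odd, whereas $\psi_j^2$ and $\Phi|_{\kappa=0}$ are even. Hence $\iint J\psi_j^2=0$, so the residues reduce to multiples of $\partial_x\psi_j^2$. These give the terms $C_js_j'$ of Eq. (11).

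Also $M(0)=0$, so $M/\kappa$ is a Schwartz function. The continuous part of $\zeta$ is then a finite sum of free Airy waves with Schwartz data, multiplied by coefficients of $p^2$ or their derivatives. By non-stationary phase, such waves tend to zero in $H^m(x>ct)$ for every $c>0$. In $x<v_2t/2$, $p$ tends exponentially to $(\kappa-ik_1)(\kappa-ik_2)$. This proves Eqs. (11) and (12).

**The evaluation of Eq. (25)** reduces it to an integral along the path of one complex pole of $u$. Let $\kappa\ne0$ be real, and use $\theta_1,\theta_2$ as integration variables. At fixed real $\theta_2$, the shift $\theta_1\to\theta_1+i\pi$ multiplies $J\psi^2$ by $e^{2\pi\alpha_1}$. The integrand decays at both ends of the strip $0\le\operatorname{Im}\theta_1\le\pi$. In the strip, $\tau$ has one zero, given by

$$k_1\coth\theta_1=k_2\tanh\theta_2\equiv y,\qquad\theta_1=\tfrac{i\pi}2+\operatorname{artanh}(y/k_1),\qquad|y|<k_2 .\tag{26}$$

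Write this curve as $x=X(t)$, with complex $t$, and put $\xi=x-X(t)$. Differentiating Eq. (26) gives

$$\dot X=4(\sigma-y^2),\qquad\dot y=4(k_1^2-y^2)(k_2^2-y^2).$$

On the curve, the exponential factor of $\psi^2$ is

$$E=e^{\pi\alpha_1}\Big(\frac{k_1-y}{k_1+y}\Big)^{i\alpha_1}\Big(\frac{k_2+y}{k_2-y}\Big)^{i\alpha_2},\qquad\dot E=8i\kappa(\sigma+\kappa^2-y^2)E .\tag{27}$$

Let $\simeq$ denote equality up to $\frac{d}{dt}(E\varrho)$, with $\varrho(y)$ rational and regular for $|y|<k_2$. If such a derivative is integrable along the curve, its integral is zero. Indeed, $E\varrho$ then has limits at $y=\pm k_2$. They must vanish, since $E$ has constant modulus and its phase diverges there.

The residue theorem yields

$$\Delta\,M=\frac{2\pi i}{1-e^{2\pi\alpha_1}}\int_{y=-k_2}^{y=k_2}\mathcal R\,dt\qquad\text{for any integrable }\mathcal R\simeq\operatorname{Res}_{\xi=0}(J\psi^2).\tag{28}$$

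Here the residue is taken at fixed $t$, rather than at fixed $\theta_2$. This is allowed because the higher-order pole terms form an $x$-derivative, and $\partial_x=k_1\partial_{\theta_1}+k_2\partial_{\theta_2}$. Their $\theta_1$-residue is therefore a total derivative of the kind just described.

The residue follows from a Painlevé expansion [14]. At fixed $t$, $\tau_x=(k_1^2-k_2^2)\sinh\theta_1\cosh\theta_2$ is proportional to $\prod_j[\cosh k_j\xi+(y/k_j)\sinh k_j\xi]$. Hence

$$\tau\propto\xi\Big[1+y\xi+\tfrac16(\sigma+2y^2)\xi^2+\tfrac16\sigma y\,\xi^3+\tfrac1{120}(\sigma^2+4k_1^2k_2^2+4\sigma y^2)\xi^4+\dots\Big],$$

and $u=-2\xi^{-2}+c_0+\sum_{n\ge2}c_n\xi^n$, with

$$c_0=\tfrac23(\sigma-y^2),\qquad c_2=\tfrac23y^4-\tfrac8{15}\sigma y^2+\text{const},\qquad c_3=\tfrac16\dot c_0,\qquad c_5=-\tfrac1{24}\dot c_2 .\tag{29}$$

The last two relations are the $\xi^0$ and $\xi^2$ terms of the KdV equation.

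Put $\lambda=\kappa^2+c_0$. By Eq. (20), the leading coefficient of $\psi^2$ is $F=(y-i\kappa)^2E$. Eq. (21) and the identity $J=u_{xx}u_t-u_xu_{xt}$ give

$$
\begin{aligned}
\psi^2&=F\xi^{-2}+\lambda F+\tfrac1{12}\dot F\,\xi+(*)\xi^2+\tfrac1{30}(\lambda\dot F-\dot\lambda F)\xi^3+\dots,\\
J&=-12\dot\lambda\,\xi^{-4}-20\dot c_2\,\xi^{-2}-4\ddot\lambda\,\xi^{-1}+(*)+\big(\tfrac43\ddot c_2+\dot\lambda^2\big)\xi+\dots
\end{aligned}\tag{30}
$$

The starred coefficients do not enter the residue. Multiply the two series, move the time derivatives off $F$, and insert Eq. (29). With $Z=\kappa^2+y^2$,

$$
\begin{aligned}
\operatorname{Res}(J\psi^2)&=-\tfrac25\dot\lambda(\lambda\dot F-\dot\lambda F)-\tfrac53\dot c_2\dot F+\big(\tfrac43\ddot c_2-4\lambda\ddot\lambda+\dot\lambda^2\big)F\\
&\simeq\tfrac35\big(5\ddot c_2-6\lambda\ddot\lambda+3\dot\lambda^2\big)F=\tfrac{12}5\big(Z\ddot Z+2\dot Z^2\big)F=\frac{12}5\,\frac FZ\,\frac{d}{dt}\big(Z^2\dot Z\big).
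\end{aligned}\tag{31}
$$

Eq. (27) implies $Z\dot F=(\dot Z+8i\kappa\Delta)F$, that is, $\frac d{dt}(F/Z)=8i\kappa\Delta F/Z^2$. One more integration by parts shows that one may take

$$\mathcal R\,dt=-\tfrac{96}5\,i\kappa\Delta\,F\dot Z\,dt=-\tfrac{192}5\,i\kappa\Delta\;y(y-i\kappa)^2E\,dy .\tag{32}$$

Substitution in Eq. (28) proves Eq. (13).

For small $\kappa$, the phase of the two powers in Eq. (13) is $\kappa\vartheta(y)$ to leading order. The function $\vartheta$ is odd, has logarithmic end-point singularities, and obeys $\vartheta'=2(\sigma-y^2)/[(k_1^2-y^2)(k_2^2-y^2)]$. Up to $O(\kappa^2)$, the integral in Eq. (13) is thus

$$i\kappa\int_{-k_2}^{k_2}\Big[\tfrac14(k_2^4-y^4)\vartheta'-2y^2\Big]dy=\frac{i\kappa k_2^2}2\int_{-k_2}^{k_2}\frac{k_2^2+y^2}{k_1^2-y^2}\,dy .\tag{33}$$

The last integrand is positive. Evaluating the integral gives Eq. (14) and completes the proof of the first result.

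**The proof of the main result** treats the approach, the collision and the separation in turn, as in [7, 9]. Some preliminaries are needed first.

Write Eq. (15) as $w_t=\partial_x(Dw-f)$, with $D=-\partial_x^2+\beta\partial_x^4$. It conserves $\int w^2$ and $\int\mathcal H$, where

$$\mathcal H=\tfrac12(w_1^2+\beta w_2^2)-V(w),\qquad V(w)=\int_0^wf .$$

For small $\varepsilon$ these laws bound $\|w\|$, and the classical energy method gives global solutions that depend continuously on their data in $H^2$ [15]. The identities below may therefore be derived for smooth solutions, and their time-integrated consequences extended by approximation.

The solitary waves solve

$$Q_j=(D+v_j)^{-1}f(Q_j).\tag{34}$$

The symbol of $(D+v_j)^{-1}$ differs from its $\varepsilon=0$ value by $O(\varepsilon)$, uniformly in a strip around the real axis. At $\varepsilon=0$, the linearization of Eq. (34) is the identity minus a compact operator, and its kernel is spanned by the odd function $s_j'$. The implicit function theorem, applied to even functions, gives $Q_j=s_j+O(\varepsilon)$ in exponentially weighted Sobolev norms (compare [16]).

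For the same reason, the linearization is bounded below on $H^2$ functions orthogonal to $Q_j'$, uniformly in $\varepsilon$. Consequently, any profile $s_j+O(\varepsilon)$ that solves Eq. (34) up to $O(\varepsilon^3)$ lies within $O(\varepsilon^3)$ of a translate of $Q_j$.

The classical coercivity estimate for a KdV soliton [17] is

$$\int(z_1^2+v_jz^2-6s_jz^2)\ge c\int(z^2+z_1^2)-C\langle z,s_j\rangle^2-C\langle z,s_j'\rangle^2 .$$

Let $R_j$ be a translate of $s_j$ or $Q_j$. Let $A\ge0$ and $B\ge cA$ be bounded weights. Suppose that, as the two centers separate, $A\to A_j>0$ and $B\to v_jA_j$ uniformly on bounded neighborhoods of center $j$. Then

$$
\begin{aligned}
\mathcal Q(z)&\equiv\int\big\{A\,[z_1^2+\beta z_2^2-6(R_1+R_2)z^2]+Bz^2\big\}\\
&\ge c\int A\,(z^2+z_1^2+\beta z_2^2)-C\sum_j\big(\langle z,R_j\rangle^2+\langle z,R_j'\rangle^2\big)-o(1)\|z\|^2,
\end{aligned}\tag{35}
$$

where $o(1)$ refers to large separation and small $\varepsilon$. As in [18], take a partition $\chi_0^2+\chi_1^2+\chi_2^2=1$ that isolates the solitons on a large scale $\ell$. Then $\sum_i(\chi_iz)_x^2=z_1^2+O(\ell^{-2})z^2$, and the single-soliton estimate applies to $\chi_1z$ and $\chi_2z$. The potential is small on the support of $\chi_0$, and the term $\beta z_2^2$ is simply kept.

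An approximate solution is built as follows. Define $\tilde v_j=4\tilde k_j^2$, close to $v_j$, by $\tilde v_j-\beta\tilde v_j^2=v_j$. In Eq. (9) replace $k_j$ by $\tilde k_j$, keeping $v_j$. The resulting function solves Eq. (3) exactly when $J$ and the $O(\varepsilon^3)$ terms are omitted. Let $U$ be its image under Eq. (2), and set

$$W=U-\frac\mu{60}\varepsilon^2\zeta,\qquad\rho=W_t-\partial_x\big(DW-f(W)\big).\tag{36}$$

By Eqs. (3) and (10), $\|\rho\|_{H^4}\le C\varepsilon^3T^C$ for $|t|\le T$. On that interval, $W-u$ and its first derivatives are $O(\varepsilon T^C)$.

As $t\to\pm\infty$, $U$ tends exponentially to two localized profiles that move rigidly with speeds $v_j$, since each soliton only adds constants to the nonlocal terms near the other. Because $J$ vanishes in this limit, each profile solves Eq. (34) up to $O(\varepsilon^3)$. Also, $e^{-\gamma T}$ is smaller than every power of $\varepsilon$.

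Hence $W(-T)$ is a sum of translates of $Q_1$ and $Q_2$, up to $O(\varepsilon^3)$. By Eq. (11), $W(T)$ is such a sum plus $-\frac\mu{60}\varepsilon^2r(T)+o(\varepsilon^2)$. The terms $C_js_j'$ are absorbed in the translations.

**During the collision**, $|t|\le T$, an error $z=w-W$ that is $O(\varepsilon^3)$ at $t=-T$ remains $O(\varepsilon^3T^C)$. To prove this, assume provisionally that $\|z\|\le\varepsilon^2$. Put

$$Y=f(W+z)-f(W),\qquad G=V(W+z)-V(W)-f(W)z,$$

so that $z_t=\partial_x(Dz-Y)-\rho$. For any weight $B(t,x)$, the functional $\mathcal G=\int[\frac12(z_1^2+\beta z_2^2+Bz^2)-G]$ obeys

$$
\begin{aligned}
\dot{\mathcal G}={}&-\int(W_t+BW_x)\big(Y-f'(W)z\big)-\int(Dz-Y+Bz)\rho\\
&+\int\big[\tfrac12B_tz^2+B_x(zY-G)\big]+\int Bz\,\partial_xDz ,
\end{aligned}\tag{37}
$$

where

$$\int Bz\,\partial_xDz=-\frac12\int\big[B_x(3z_1^2+5\beta z_2^2)-B_{xxx}(z^2+5\beta z_1^2)+\beta z^2\partial_x^5B\big].\tag{38}$$

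On a fixed interval $|t|\le T_0$, take $B$ to be a large constant. Then $\mathcal G$ is comparable to $\|z\|^2$, and Gronwall's inequality loses only a constant factor.

For $T_0\le|t|\le T$, take $B=B_0(x/t)\ge v_2$. Here $B_0$ is smooth, $B_0(v_j)=v_j$, and $B_0'$ has compact support in $(v_2,v_1)$. Let $R_j=s_j(x-v_jt-x_j^\pm)$. Both $W-R_1-R_2$ and $W_t+BW_x$ are $O(e^{-\gamma|t|}+\varepsilon T^C)=O(|t|^{-3})$. Define

$$n_j=\langle z,R_j\rangle,\qquad l_j=\frac{\langle z,R_j'\rangle}{\langle R_j',R_j'\rangle},\qquad z^\perp=z-\sum_jl_jR_j' .$$

For $\chi=R_j$ or $R_j'$, and with $L_j=D+v_j-6R_j$,

$$\frac d{dt}\langle z,\chi\rangle=-\langle z,L_j\chi'\rangle+O(\eta),\qquad\eta=|t|^{-3}\|z\|+\|\rho\|_{H^4}.$$

Now $L_jR_j'=O(\varepsilon)$. In addition, all derivatives of $B$ are $O(1/|t|)$ and are supported where the $R_j$ are exponentially small. Together with Eqs. (37) and (38), these facts give

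$$|\dot n_j|\le C\eta,\qquad|\dot l_j|\le C(\|z^\perp\|+\eta),\qquad|\dot{\mathcal G}|\le\frac C{|t|}\|z^\perp\|^2+C\eta\|z\| .\tag{39}$$

They also give $2\mathcal G=\mathcal Q(z^\perp)+O(|t|^{-3}\|z\|^2)$, with $A=1$. By Eq. (35), for large fixed $K$ and $T_0$, the quantity

$$\mathcal N=\mathcal G+K\sum_jn_j^2+t^{-2}\sum_jl_j^2$$

is comparable to $\|z^\perp\|^2+t^{-2}\sum_jl_j^2$. In particular, $c\,t^{-2}\|z\|^2\le\mathcal N\le C\|z\|^2$. Eq. (39) then yields

$$|\dot{\mathcal N}|\le\frac C{|t|}\,\mathcal N+C|t|\,\|\rho\|_{H^4}\sqrt{\mathcal N}.\tag{40}$$

Integration loses only a power of $T$. Joining the three intervals gives $\|w-W\|\le C\varepsilon^3T^C=o(\varepsilon^2)$, which also justifies the provisional assumption by continuity.

**Outside the collision**, the estimates rest on the monotonicity method of [18, 19], extended here to the fifth-order term. Let $\phi=\frac12[1+\tanh\delta(x-\bar x(t))]$, where the speed $\bar v=d\bar x/dt$ lies in $[v_2/4,2v_1]$. With $h=Dw-f$,

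$$
\begin{aligned}
\frac d{dt}\int\tfrac12\phi w^2&=\int\phi_x\big(wf-V-\tfrac12\bar vw^2\big)+\int\phi w\,\partial_xDw,\\
\frac d{dt}\int\phi\mathcal H&=-\bar v\int\phi_x\mathcal H-\int h\big[\phi_x(\tfrac12h-w_2+2\beta w_4)+\phi_{xx}(3\beta w_3-w_1)+\beta\phi_{xxx}w_2\big].
\end{aligned}\tag{41}
$$

The last term of the first identity is given by Eq. (38). In the last integral of the second, the terms that contain $\phi_x$ but not $f$ contribute

$$-\int\phi_x\big(\tfrac32w_2^2+4\beta w_3^2+\tfrac52\beta^2w_4^2\big)+2\beta\int\phi_{xxx}w_2^2 .$$

Since $|\partial_x^{n+1}\phi|\le C\delta^n\phi_x$, a small fixed $\delta$ lets the negative quadratic terms absorb those with higher derivatives of $\phi$. By Young's inequality and the boundedness of $w$, the terms with $f$ or $V$ cost at most $C\int\phi_x|w|^3$.

From here on, write $w=R_1+R_2+z$, with $R_j=Q_j(x-x_j(t))$. As long as $\|z\|\le\varepsilon$ and $|x_1-x_2|\ge cT$, the implicit function theorem fixes the $x_j$ through $\langle z,R_j'\rangle=0$. Differentiating these conditions gives $\dot x_j=v_j+O(\varepsilon)$. Since $|w|^3\le C\varepsilon w^2+C(|R_1|+|R_2|)$, Eq. (41) implies, for each fixed $\nu\ge0$,

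$$\frac d{dt}\int\phi\,\big(\tfrac12w^2+\nu\mathcal H\big)\le\int\phi_x\big(C|w|^3-cw^2\big)\le C\sum_je^{-\gamma|\bar x-x_j|}.\tag{42}$$

In each application below, the distances $|\bar x-x_j|$ exceed $cT$ and change at a rate bounded away from zero. The total increase of the integral in Eq. (42) is then $O(e^{-\gamma T})$, however long the time interval. Such a quantity will be called almost decreasing.

Again put $n_j=\langle z,R_j\rangle$. Up to errors $O(\|z\|^3+e^{-\gamma T})$, the conservation laws state that

$$n_1+n_2+\tfrac12\int z^2\qquad\text{and}\qquad-v_1n_1-v_2n_2+\tfrac12\int\big[z_1^2+\beta z_2^2-f'(R_1+R_2)z^2\big]\tag{43}$$

keep their initial values, before and after the collision. Since $v_1\ne v_2$, Eq. (16) gives $n_j=O(\varepsilon^3+\|z\|^2)$.

Finally, let $A$ and $B$ be combinations of constants and functions $\phi$ that meet the conditions of Eq. (35). By Eq. (34), the terms linear in $z$ drop out of the weighted energy:

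$$\mathcal F\equiv\int\big(A\mathcal H+\tfrac12Bw^2\big)=\text{const}+\tfrac12\mathcal Q(z)+O\big(\varepsilon\|z\|^2+e^{-\gamma T}\big).\tag{44}$$

Three choices of weights complete the proof. In all of them, $\phi$ is centered at $(x_1+x_2)/2$.

Before the collision the fast soliton is on the left. Take

$$A=v_1^{-2}+(v_2^{-2}-v_1^{-2})\phi,\qquad B=v_1^{-1}+(v_2^{-1}-v_1^{-1})\phi .$$

Both coefficients of $\phi$ are positive, so $\mathcal F$ is almost decreasing. Eqs. (16), (35) and (44) give $\|z\|\le C\varepsilon^3$. This holds until $x_2-x_1$ has fallen to the separation of the two waves in $W(-T)$, which is $(v_1-v_2)T+O(1)$. Call that instant $t=-T$, and translate $x$ so that the positions agree. Then $\|w(-T)-W(-T)\|=O(\varepsilon^3)$.

The collision estimate now gives the last statement of Eq. (17). Restoring the orthogonality conditions moves the $x_j$ by only $o(\varepsilon^2)$, because $r(T)$ tends to zero near the solitons.

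After the collision the fast soliton is on the right. Take $A=1$ and $B=v_2+(v_1-v_2)\phi$. The same argument gives $\|z\|\le C\varepsilon^2$ for all $t\ge T$, which completes Eq. (17).

For the sharp constants, let $\phi_0$ be a second weight, centered at $v_2t/2$, and take

$$A=\phi_0,\qquad B=v_2\phi_0+(v_1-v_2)\phi .$$

At $t=T$, $\mathcal Q(z)=o(\varepsilon^4)$, because $r$ tends to zero in $H^2(x>v_2t/4)$. Since $\mathcal F$ is almost decreasing, Eqs. (35) and (44) give, uniformly in $t\ge T$,

$$\int\phi_0\,(z^2+z_1^2+\beta z_2^2)=o(\varepsilon^4),\qquad\mathcal F(t)-\mathcal F(T)=o(\varepsilon^4).\tag{45}$$

Moreover, $\mathcal F$ is the sum of three almost decreasing quantities:

$$\int\phi_0\big(\mathcal H+\tfrac14v_2w^2\big),\qquad\tfrac14v_2\int\phi_0w^2,\qquad\tfrac12(v_1-v_2)\int\phi w^2 .$$

Each of them therefore changes by $o(\varepsilon^4)$. By the conservation laws, so do $\int(1-\phi_0)w^2$ and $2\int(1-\phi_0)\mathcal H$. By Eq. (45), these equal $\int z^2$ and $\int(z_1^2+\beta z_2^2)$ up to $o(\varepsilon^4)$. Their values at $t=T$ follow from Eqs. (12) and (17) and Plancherel's theorem. This proves Eq. (18).

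Eq. (43) now gives

$$2(\delta n_1+\delta n_2)=-\varepsilon^4\mathcal E_0+o(\varepsilon^4),\qquad2(v_1\delta n_1+v_2\delta n_2)=\varepsilon^4\mathcal E_1+o(\varepsilon^4).\tag{46}$$

Both initially and for $t\ge T$, one has $P_j=\int Q_j^2+2n_j+o(\varepsilon^4)$. Solving Eq. (46) proves Eq. (19), and with it the main result.

The scope of the two results is different. Eqs. (11)–(14) describe the perturbation series of Eq. (1) for arbitrary coefficients. The statements about true solutions are proved for Eq. (15) only, and the admissible $\varepsilon$ depends on $k_1$ and $k_2$. For $d=0$ and $g_4\ne0$, they answer the question of [9] for every fixed speed ratio. The shape of the trailing wave is identified at $t=T$. Later, only its norms and its position behind the solitons are controlled, so the eventual emergence of a very small soliton from it is not excluded.

The picture proposed in [1], in which all new waves ride on the soliton trajectories, is thus exact in first order, and fails in second order precisely when $\mu\ne0$. For Eq. (15) with $\mu\ne0$, every collision of two sufficiently small solitary waves with a given speed ratio leaves a permanent remainder. The slow soliton supplies both this remainder and the gain of the fast one.
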